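\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem*{thD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Soul}{\Sigma}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\RN}{R^{\nabla}}
\newcommand{\CO}{\mathcal{R}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

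\title[Souls of higher rank]{Nonnegative Curvature on Vector Bundles over
Symmetric Spaces of Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C20; Secondary 53C07, 53C35}
\keywords{nonnegative curvature, soul, symmetric space, connection,
Yang--Mills flow}

\begin{abstract}
We solve the converse soul problem for every soul which is a simply connected
symmetric space without factors of rank one. A vector bundle over such a
space is the normal bundle of that soul in a complete manifold of nonnegative
curvature if and only if it is homogeneous. No assumption is made on the rank
of the bundle or on the metric away from the soul. In particular, if the soul
is a simply connected simple Lie group of rank at least two with a
bi-invariant metric, then its normal bundle is trivial. The obstruction
survives the addition of trivial bundles. It comes from a rigidity theorem for
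connections which are flat along the flats of a symmetric space, which we
prove with the Yang--Mills flow.
\end{abstract}

\maketitle

\section{Introduction}

By the soul theorem of Cheeger and Gromoll~\cite{CG}, an open (that is,
complete and noncompact) manifold of nonnegative sectional curvature is
diffeomorphic to the normal bundle of a compact totally geodesic submanifold,
its soul. The converse soul problem asks which bundles arise in this way.
Homogeneous vector bundles always do. So do all bundles over $S^4$~\cite{GZ1},
many bundles over other $4$-manifolds and over
$\mathbb{C}P^3$~\cite{GZ2},\cite{Shen}, and, after adding a trivial bundle,
all bundles over compact symmetric spaces of rank one~\cite{Rigas},\cite{GA}.
The known topological obstructions need an infinite fundamental
group~\cite{OW},\cite{BK1},\cite{BK2}. Their model is the theorem of
\"Ozaydin and Walschap that a flat soul has a flat normal bundle~\cite{OW}.

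Over a simply connected base one can first ask a more precise question: given
a Riemannian manifold $\Soul$, which bundles occur as the normal bundle of a
soul \emph{isometric} to $\Soul$? Guijarro and Walschap showed that there are
finitely many of each rank once an upper bound on the ambient curvature is
fixed~\cite{GW}. Strake and Walschap~\cite{SW} and Tapp~\cite{Tapp} found
differential inequalities which the normal connection must satisfy, and Tapp
asked whether his necessary condition is also sufficient. The difficulty is to
extract topology from such conditions when nothing bounds the curvature of the
fibers.

We answer the question completely for a large class of souls. Throughout the
paper, a \emph{symmetric space of higher rank} is a compact simply connected
Riemannian symmetric space all of whose irreducible factors have rank at least
two. We write it as $\Soul=G/K$, where $G$ is the simply connected compact
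group whose Lie algebra consists of the Killing fields of $\Soul$. A vector
bundle over $\Soul$ is \emph{homogeneous} if it is isomorphic to
$G\times_K\R^k$ for some orthogonal representation of $K$.

\begin{thA}
Let $\Soul$ be a symmetric space of higher rank, and let $E$ be a real vector
bundle over $\Soul$. There is an open manifold of nonnegative curvature with
soul $\Soul$ and normal bundle $E$ if and only if $E$ is homogeneous.
\end{thA}

Homogeneous bundles over a Lie group are trivial, which gives:

\begin{cor}\label{C:Lie}
Suppose that the soul of an open manifold $M$ of nonnegative curvature is
isometric to a compact simply connected Lie group $L$ without $SU(2)$ factors,
with a bi-invariant metric. Then the normal bundle of the soul is trivial, so
$M$ is diffeomorphic to $L\times\R^k$.
\end{cor}

We make some remarks on the scope of these statements.

\begin{itemize}
\item
They exclude most bundles. If $K$ is semisimple, there are only finitely many
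homogeneous bundles of each rank. On the other hand, if $H^{4j}(\Soul;\Q)\ne0$
for some $j>0$, there are infinitely many bundles of each rank greater than
$\dim\Soul$. Both conditions hold for the Grassmannians of quaternionic
$p$-planes in $\mathbb{H}^{p+q}$ with $p,q\ge2$. Theorem A also excludes
bundles which no real characteristic class detects.

\item
The obstruction is stable. Pull back a bundle over $S^8$ with $p_2\neq0$ by a
map $SU(3)\to S^8$ of degree one. The resulting bundle $E$ can have any rank
$\geq5$, and no bundle $E\oplus\R^j$ is the normal bundle of a bi-invariant
soul $SU(3)$. So the stable existence theorem of Rigas~\cite{Rigas} and
Gonz\'alez-\'Alvaro~\cite{GA} does not extend to symmetric souls of higher
rank. Gonz\'alez-\'Alvaro and Zibrowius~\cite{GAZ} approach the stable
problem by asking which bundles are stably homogeneous. For our souls, this
sufficient condition is also necessary.

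\item
The metric on the soul is part of the hypothesis. We do not exclude the
possibility that a non-homogeneous bundle carries a nonnegatively curved metric
with some other soul, and so we do not settle the unrestricted question of
Cheeger and Gromoll. Our argument also says nothing about souls of rank one.
\end{itemize}

The only consequence of nonnegative curvature that we use is an inequality of
Walschap~\cite{Wal}, recorded in~\cite[Corollary 2.5]{Tapp}. It forces the
normal curvature to vanish on every tangent $2$-plane of the soul which has
zero sectional curvature. We call a connection with this property \emph{flat on
flats}. The next theorem shows that this one pointwise condition already
determines which bundles occur.

\begin{thB}
Let $\Soul=G/K$ be a symmetric space of higher rank, let $H$ be a compact Lie
group, and let $P\to\Soul$ be a principal $H$-bundle. The following are
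equivalent:
\begin{enumerate}
\item $P$ admits an $H$-invariant metric of nonnegative curvature for which
$P\to\Soul$ is a Riemannian submersion.
\item $P$ admits a connection which is flat on flats.
\item $P$ is isomorphic to $G\times_KH$ for some homomorphism $K\to H$.
\end{enumerate}
\end{thB}

\begin{itemize}
\item
There is a corresponding statement for sphere bundles. The sphere bundle of
$E$ admits a metric of nonnegative curvature for which the projection to
$\Soul$ is a Riemannian submersion, with horizontal distribution given by a
metric connection in $E$, if and only if $E$ is homogeneous. This covers the
connection metrics and warped connection metrics of~\cite{Tapp}.

\item
Guijarro, Sadun and Walschap proved that bundles with \emph{parallel}
curvature over simply connected symmetric spaces are homogeneous~\cite{GSW}.
A connection which is flat on flats need be neither parallel nor invariant. For
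example, if $\xi$ is any Killing field, the connection $d+i\xi^{\flat}$ in the
trivial complex line bundle is flat on flats. What we prove is that the
Yang--Mills flow carries every such connection, along a subsequence of times
and up to gauge, to one with parallel curvature.

\item
For abelian $H$ the condition is linear. It is then close to the questions on
differential forms and flat tori studied by Gasqui and Goldschmidt~\cite{GG}.
\end{itemize}

Belegradek and Kapovitch showed that a torus factor of the soul cannot carry
any of the topology of the normal bundle, after passing to a finite
cover~\cite{BK1},\cite{BK2}. A factor of higher rank behaves in a similar way,
whatever the other factor is.

\begin{thC}
Suppose that the soul of an open manifold of nonnegative curvature is a
Riemannian product $\Soul\times N$, where $\Soul=G/K$ is a symmetric space of
higher rank. Let $E$ be the normal bundle, and let $E_N$ be its restriction to
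$N$. Then $K$ acts orthogonally on the fibers of $E_N$ in such a way that
$E\cong G\times_KE_N$. If $\Soul$ is a Lie group with a bi-invariant metric,
then $E$ is the pullback of $E_N$.
\end{thC}

Finally, the obstruction persists when the metric of the soul is perturbed,
provided that the fibers do not become arbitrarily curved at the soul.

\begin{thD}
Let $(\Soul,g_0)$ be a symmetric space of higher rank, let $E$ be a vector
bundle over $\Soul$ which is not homogeneous, and let $\Lambda>0$. Then $g_0$
has a $C^2$-neighborhood $\mathcal U$ with the following property. If an open
manifold of nonnegative curvature has soul $(\Soul,g)$ with $g\in\mathcal U$
and normal bundle $E$, then some $2$-plane normal to the soul has curvature
greater than $\Lambda$.
\end{thD}

The paper is organized as follows. Section 2 collects background on souls and
symmetric spaces. In Section 3 we show that a connection is flat on flats
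exactly when its curvature takes values in the holonomy algebra of $\Soul$, and
that the divergence of the curvature then determines its full covariant
derivative. In Section 4 we use this to reduce the Yang--Mills flow to a system
of heat equations, so that no singularity can form. Theorems A and B are proved
in Section 5, and Theorems C and D in Section 6.

\section{Background: Flat planes in the soul}

Our curvature convention is $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, and we
write $k(X,Y)=\lb R(X,Y)Y,X\rb$. Let $M$ be an open manifold of nonnegative
curvature with soul $\Soul$, and let $\RN$ be the curvature of the normal
connection.

\begin{prop}[Walschap~\cite{Wal}; see {\cite[Corollary 2.5]{Tapp}}]\label{P:Wal}
If $X,Y$ are tangent and $U,V$ are normal to the soul at the same point, then
\[
9\,\lb\RN(X,Y)U,V\rb^2\le4\,k(X,Y)\,k(U,V).
\]
\end{prop}

\begin{definition}
A connection over a Riemannian manifold, with curvature form $F$, is \emph{flat
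on flats} if $F(X,Y)=0$ whenever $k(X,Y)=0$.
\end{definition}

Since the soul is totally geodesic, Proposition~\ref{P:Wal} says that its
normal connection is flat on flats.

From now on $\Soul=G/K$ is a symmetric space of higher rank. We recall some
standard facts, which can be found in~\cite{Hel}. Let $\fp$ be a tangent space
of $\Soul$. We identify bivectors, $2$-forms and skew endomorphisms of $\fp$ by
\[
(X\wedge Y)Z=\lb X,Z\rb Y-\lb Y,Z\rb X,\qquad \omega(X,Y)=\lb\omega X,Y\rb .
\]
We give $\so(\fp)$ the inner product
$\lb\omega,\eta\rb=-\frac12\tr(\omega\eta)$, so that
$\lb\omega,X\wedge Y\rb=\omega(X,Y)$. The isotropy representation identifies the
Lie algebra of $K$ with the holonomy algebra $\fk\subset\so(\fp)$. We use the
same letter $\fk$ for the corresponding parallel subbundle of
$\Lambda^2T\Soul$. It contains $\nabla\xi$ for every Killing field $\xi$.

The curvature operator $\CO(X\wedge Y)=-R(X,Y)$ is parallel, positive definite
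on $\fk$, and zero on $\fk^{\perp}$. Therefore
\begin{equation}\label{E:flat}
k(X,Y)=0\iff X\wedge Y\in\fk^{\perp}\iff Y\perp\fk X .
\end{equation}
The irreducible factors of $\Soul$ give splittings $\fp=\bigoplus\fp_j$ and
$\fk=\bigoplus\fk_j$, with $\fk_j\subset\so(\fp_j)$ acting irreducibly. On
$\fp_j$ the Ricci tensor is a positive constant $c_j$. If $\fa\subset\fp_j$ is a
maximal flat subspace, then $\dim\fa\ge2$. The vectors of $\fa$ outside a finite
set of root hyperplanes are called regular, and an element of $\fk_j$ which
annihilates a regular vector annihilates all of $\fa$.

We also recall the classical half of Theorem A.

\begin{lem}\label{L:easy}
Every homogeneous vector bundle over $\Soul$ has a complete metric of
nonnegative curvature whose soul is the zero section, with the given metric.
\end{lem}

\begin{proof}
Choose a bi-invariant metric on $G$ which induces the metric of $\Soul$, and
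give $G\times_K\R^k$ the quotient of the product metric. It has nonnegative
curvature by O'Neill's formula, and its zero section is isometric to $\Soul$. A
ray from $[e,0]$ lifts to a ray in $G\times\R^k$. So these rays are the curves
$t\mapsto[e,tw]$ with $|w|=1$, and their Busemann functions are
$[g,v]\mapsto\max_{a\in K}\lb v,aw\rb$. The supremum over $w$ is $|v|$. Its
minimum set is the zero section, which has no boundary and is therefore the
soul.
\end{proof}

\section{The first derivative of the curvature}

This section is pointwise linear algebra. It is the only place where the rank
of $\Soul$ enters.

We use the holonomy theorem of Simons~\cite{Sim} (see also~\cite{Olm}) in the
following form. Let $\widetilde K$ be a compact connected group acting
orthogonally and irreducibly on a Euclidean space, and let $R\neq0$ be an
algebraic curvature tensor with all $R(X,Y)$ in the Lie algebra of
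$\widetilde K$. If $\widetilde K$ is not transitive on the unit sphere, then
$\widetilde K$ fixes $R$.

\begin{lem}\label{L:span}
The bivectors $X\wedge Y$ with $k(X,Y)=0$ span $\fk^{\perp}$. Hence a connection
over $\Soul$ is flat on flats if and only if its curvature is a section of
$\fk\otimes\ad P$.
\end{lem}

\begin{proof}
Let $\omega\in\so(\fp)$ vanish on all flat planes. We must show that
$\omega\in\fk$. Planes spanned by vectors from different factors are flat, so
$\omega$ preserves each $\fp_j$, and we may assume that $\Soul$ is irreducible.

By~\eqref{E:flat}, $\omega X$ is orthogonal to $(\fk X)^{\perp}$ for every $X$.
Thus the vector field $X\mapsto\omega X$ is tangent to the orbits of $K$. It
follows that $\exp(t\omega)$ lies in the identity component $\widetilde K$ of
the group of orthogonal maps which preserve every $K$-orbit. This compact group
contains the isotropy representation of $K$ and has the same orbits. It is
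therefore irreducible, and it is not transitive on the unit sphere because the
rank is at least two. By Simons' theorem it fixes $R$. An orthogonal map which
fixes $R$ is the differential of an isometry of $\Soul$, so $\omega\in\fk$.
\end{proof}

\begin{lem}\label{L:small}
There is no subalgebra $\su(2)\subset\fk_j$ which is transitive on the unit
sphere of a subspace $U\subset\fp_j$ of dimension $\geq2$ and acts trivially on
$U^{\perp}$.
\end{lem}

\begin{proof}
Suppose there is one, and fix a maximal flat subspace $\fa\subset\fp_j$, with
root hyperplanes $\fa_1,\dots,\fa_N$. Let $\pi$ be the orthogonal projection to
$U$. If $X\in\fa$ and $\pi X\ne0$, then $\su(2)X=U\cap(\pi X)^{\perp}$.
By~\eqref{E:flat} this space is orthogonal to $\fa$. Hence $\pi|_{\fa}$ has rank
at most one.

If its rank is one, then $\su(2)$ annihilates the hyperplane
$\ker(\pi|_{\fa})$ but not $\fa$. This hyperplane then contains no regular
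vector, so it is one of the $\fa_l$. In either case, $U\perp\fa_l$ for some $l$.

The same applies to $aU$ for every $a\in K$. So the connected group $K$ is
covered by the finitely many closed real-analytic sets
$\{a: aU\perp\fa_l\}$. One of them has an interior point, and is therefore all
of $K$. But the spaces $aU$ span $\fp_j$ by irreducibility, and $\fa_l\ne0$.
This is a contradiction.
\end{proof}

The next proposition describes the tensors which can occur as the covariant
derivative of a closed $\fk$-valued $2$-form. Such tensors appear in Lorentzian
holonomy as ``weak curvature tensors'', and Galaev computed them for all
irreducible Riemannian holonomy algebras~\cite{Gal}. For irreducible $\Soul$ the
proposition is contained in his tables. We give a proof which does not use the
classification of symmetric spaces.

\begin{prop}\label{P:prolong}
Let $B:\fp\to\fk$ be a linear map such that
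\begin{equation}\label{E:cyc}
\lb B(X)Y,Z\rb+\lb B(Y)Z,X\rb+\lb B(Z)X,Y\rb=0
\end{equation}
for all $X,Y,Z$. Then $B(X)=\CO(X\wedge u)$, where $u\in\fp$ is determined by
$\Ric(u)=\sum_iB(e_i)e_i$ for an orthonormal basis $\{e_i\}$.
\end{prop}

\begin{proof}
The map $X\mapsto\CO(X\wedge u)$ satisfies~\eqref{E:cyc} by the first Bianchi
identity, and $\sum_i\CO(e_i\wedge u)e_i=\Ric(u)$. After subtracting it, we may
assume that $\sum_iB(e_i)e_i=0$, and we must prove that $B=0$.

Let $\{Z_a\}$ be an orthonormal basis of $\fk$, and write
$B(X)=\sum_a\lb b_a,X\rb Z_a$. Our assumption is that $\sum_aZ_ab_a=0$. Put
$B_{ijl}=\lb B(e_i)e_j,e_l\rb$, so that $\sum B_{ijl}^2=2\sum|b_a|^2$.
Multiplying~\eqref{E:cyc} by $B_{ijl}$ and summing gives
$\sum B_{ijl}^2=2\sum B_{ijl}B_{jil}$. Therefore
\begin{align*}
\sum_a|b_a|^2&=\sum_{a,b}\lb Z_ab_b,Z_bb_a\rb
=\Big|\sum_aZ_ab_a\Big|^2+\sum_{a,b}\lb[Z_a,Z_b]b_b,b_a\rb .
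\end{align*}
Let $\beta=\sum_ab_a\otimes Z_a\in\fp\otimes\fk$, and let
$T=-\sum_cZ_c\otimes\ad Z_c$. By the invariance of the inner product on $\fk$,
the last sum is $\lb T\beta,\beta\rb$. So
\begin{equation}\label{E:T}
|\beta|^2=\lb T\beta,\beta\rb ,
\end{equation}
and it suffices to show that every eigenvalue of the symmetric operator $T$ is
less than $1$.

The operator $T$ vanishes on the tensor product of $\fp$ with the center of
$\fk$, and it preserves $\fp\otimes\mathfrak s$ for each simple ideal
$\mathfrak s\subset\fk$. Fix $\mathfrak s$, with highest root $\theta$. On
$\fp\otimes\mathfrak s$ we have
\[
2T=C_{\fp\otimes\mathfrak s}-C_{\fp}\otimes1-1\otimes C_{\mathfrak s},
\]
where $C$ denotes the nonnegative Casimir operator of $\mathfrak s$ for our
inner product. On the irreducible representation of highest weight $\nu$, the
Casimir operator is $\lb\nu,\nu+2\rho\rb$, with $\rho$ half the sum of the
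positive roots. This increases with $\nu$ in the dominance order. Hence the
largest eigenvalue of $T$ on $\fp\otimes\mathfrak s$ is the largest of the
numbers $\lb\lambda,\theta\rb$, where $\lambda$ runs over the highest weights of
$\mathfrak s$ in $\fp\otimes\mathbb C$.

Let $m_1,\dots,m_n$ be the integer weights on $\fp\otimes\mathbb C$ of the
coroot $\theta^{\vee}$, and let $m\geq1$ be the largest of them. Then
$|\theta^{\vee}|^2=\frac12\sum m_i^2$ and $|\theta|^2=4/|\theta^{\vee}|^2$. So
the largest eigenvalue is
\[
\frac{m|\theta|^2}{2}=\frac{4m}{\sum_im_i^2}.
\]
Now decompose $\fp$ under the subalgebra $\su(2)$ of the root $\theta$.
\begin{itemize}
\item If $m\ge3$, then $\sum m_i^2\ge2m^2+2(m-2)^2>4m$.
\item If $m=2$, then $\sum m_i^2\ge8$, with equality only if $\fp$ is the sum of
the adjoint representation $\R^3$ and a trivial one.
\item If $m=1$, then $\fp$ is the sum of $d\ge1$ copies of the standard
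representation $\R^4$ and a trivial one, and $\sum m_i^2=4d$.
\end{itemize}
So the eigenvalue is less than $1$ unless the nontrivial part of $\fp$ is a
single $\R^3$ or $\R^4$. Since $\mathfrak s$ lies in some $\fk_j$,
Lemma~\ref{L:small} excludes both cases.
\end{proof}

Let $P\to\Soul$ be a principal bundle with compact structure group $H$, and fix
an invariant inner product on the Lie algebra of $H$. For a connection on $P$
with curvature $F$, we write $D$ for the covariant derivative on tensors with
values in $\ad P$, $\Delta=\tr D^2$ for the rough Laplacian, $d$ for the
covariant exterior derivative, and $\delta$ for its adjoint. We identify vector
fields with $1$-forms.

\begin{cor}\label{C:DF}
If the connection is flat on flats, then there is a vector field $u$ with values
in $\ad P$ such that
\[
D_XF=\CO(X\wedge u),\qquad \delta F=-\Ric(u),\qquad \Delta F=\CO(du).
\]
In particular, if $\delta F=0$, then $F$ is parallel.
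\end{cor}

\begin{proof}
By Lemma~\ref{L:span}, $F$ takes values in the parallel bundle $\fk$, and hence
so does $D_XF$. By the Bianchi identity $dF=0$, each $\ad P$-component of the
map $X\mapsto D_XF$ satisfies~\eqref{E:cyc}. The first two formulas now follow
from Proposition~\ref{P:prolong}, since $\delta F=-\sum_i(D_{e_i}F)e_i$. As $\CO$
is parallel, $\Delta F=\sum_i\CO(e_i\wedge D_{e_i}u)=\CO(du)$.
\end{proof}

\section{The Yang--Mills flow}

The Yang--Mills flow of a connection $A$ is the equation
$\partial_tA=-\delta F$. Along it,
\begin{equation}\label{E:flow}
\partial_tF=-d\delta F,\qquad
\frac{d}{dt}\int_{\Soul}|F|^2=-2\int_{\Soul}|\delta F|^2 .
\end{equation}
We use the following standard facts. They hold for a fixed principal bundle
with compact structure group over a closed Riemannian manifold of any dimension.
See~\cite[Section 6.3]{DK}, \cite{Str} and \cite{Wei} for the first two, and
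\cite{Uhl} and \cite{Weh} for the third.

\begin{enumerate}
\item[(Y1)] For every $\Lambda$ there is $t_0>0$ such that the flow starting at
any smooth connection with $|F|\le\Lambda$ has a smooth solution on $[0,t_0]$,
with $|F|\le2\Lambda$. Consequently, a solution extends as long as its curvature
remains bounded.
\item[(Y2)] If $|F|\le2\Lambda$ on $[t-t_0,t]$, then
$|D^jF|\le C(j,\Lambda,t_0)$ at time $t$, for all $j$.
\item[(Y3)] A sequence of connections for which each $|D^jF|$ is uniformly
bounded has a subsequence which, after gauge transformations, converges smoothly
to a connection on the same bundle.
\end{enumerate}

In dimensions greater than four the flow can develop singularities. We show that
it does not if the initial connection is flat on flats. The first step is
modeled on the fact that, over a K\"ahler manifold, the flow preserves
curvatures of type $(1,1)$~\cite{Don}. Write $F=F^{\fk}+F^{\perp}$ according to
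the splitting $\Lambda^2T\Soul=\fk\oplus\fk^{\perp}$.

\begin{lem}\label{L:preserve}
If $|F|\le\Lambda$ on $[0,t]$, then
$\sup|F^{\perp}(t)|\le e^{Ct}\sup|F^{\perp}(0)|$, where $C$ depends only on
$\Lambda$, $\Soul$ and $H$. In particular, the flow preserves the condition of
being flat on flats.
\end{lem}

\begin{proof}
Since $dF=0$, the Weitzenb\"ock formula turns~\eqref{E:flow} into
\[
\partial_tF=\Delta F-\mathcal KF+Q(F,F).
\]
Here $\mathcal K=-\sum_a\ad(\CO Z_a)\ad(Z_a)$ is the Riemannian curvature term
on $2$-forms, with $\{Z_a\}$ an orthonormal basis of $\fk$. The bilinear term is
\[
Q(\alpha\otimes x,\beta\otimes y)=c\,[\alpha,\beta]\otimes[x,y],
\]
where $c$ is a universal constant and $[\alpha,\beta]$ is the commutator in
$\so(T\Soul)$.

Both $\Delta$ and $\mathcal K$ preserve the splitting. Because $\fk$ is a
subalgebra, $Q(F^{\fk},F^{\fk})$ has no component in $\fk^{\perp}$. So
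$|Q(F,F)^{\perp}|\le C'|F|\,|F^{\perp}|$, and
\[
(\partial_t-\Delta)|F^{\perp}|^2\le2C|F^{\perp}|^2 .
\]
The maximum principle gives the estimate. The last assertion follows from it and
Lemma~\ref{L:span}.
\end{proof}

\begin{prop}\label{P:bound}
The flow starting at a connection which is flat on flats exists for all $t\ge0$,
and its curvature is bounded uniformly in $t$.
\end{prop}

\begin{proof}
By Lemma~\ref{L:preserve}, the connection is flat on flats as long as it exists.
So $\partial_tF$ takes values in $\fk$, and Corollary~\ref{C:DF} applies at each
time. Let $\pi_{\fk}$ be the orthogonal projection to $\fk$, and let $\mathbf c$
be the endomorphism of $\fk$ which equals the Einstein constant $c_j$ on
$\fk_j$. Since $\fk_j\subset\Lambda^2\fp_j$, we have
\[
\partial_tF=\pi_{\fk}\,d(\Ric u)=\mathbf c\,\pi_{\fk}(du),
\qquad
\Delta F=\CO\,\pi_{\fk}(du).
\]
Eliminating $du$ gives
\begin{equation}\label{E:heat}
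\partial_tF=S\,\Delta F,\qquad S=\mathbf c\,(\CO|_{\fk})^{-1}.
\end{equation}

The endomorphism $S$ of $\fk$ is parallel, symmetric and positive definite, so
its eigenbundles are parallel. Let $F_s$ be the component of $F$ in the
eigenbundle with eigenvalue $s>0$. Then $\partial_tF_s=s\Delta F_s$, and
\[
(\partial_t-s\Delta)|F_s|^2=-2s\,|DF_s|^2\le0 .
\]
By the maximum principle, $\sup|F_s|$ is nonincreasing for each $s$. Hence $F$ is
uniformly bounded, and the solution exists for all time by (Y1).
\end{proof}

\begin{cor}\label{C:parallel}
If $P$ admits a connection which is flat on flats, then it admits a connection
whose curvature is a parallel section of $\fk\otimes\ad P$.
\end{cor}

\begin{proof}
Run the flow. By~\eqref{E:flow}, there are times $t_i\to\infty$ at which
$\int|\delta F|^2\to0$. By Proposition~\ref{P:bound}, (Y2) and (Y3), a
subsequence of the connections at these times converges smoothly, after gauge
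transformations, to a connection on $P$. The limit is flat on flats and has
$\delta F=0$. Its curvature is parallel by Corollary~\ref{C:DF}.
\end{proof}

\section{Proof of Theorems A and B}

The following lemma is a case of the theorem of Guijarro, Sadun and
Walschap~\cite{GSW}. We include the short proof.

\begin{lem}\label{L:lift}
If $P$ has a connection whose curvature is a parallel section of
$\fk\otimes\ad P$, then $P\cong G\times_KH$ for some homomorphism $K\to H$.
\end{lem}

\begin{proof}
Let $\xi$ be a Killing field on $\Soul$. Then $\nabla\xi\in\fk$ and
$\nabla_X(\nabla\xi)=R(X,\xi)=-\CO(X\wedge\xi)$. Define a section of $\ad P$ by
\[
\mu=\lb(\CO|_{\fk})^{-1}F,\nabla\xi\rb .
\]
Since $F$ is parallel and takes values in $\fk$, we get
$D_X\mu=-\lb F,X\wedge\xi\rb=F(\xi,X)$. Let $\tilde\xi$ be the horizontal lift of
$\xi$ minus the vertical field defined by $\mu$. It is $H$-invariant, and the Lie
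derivative of the connection form along it is $i_{\xi}F-D\mu=0$.

Let $\hat\fg$ be the Lie algebra of $H$-invariant vector fields on $P$ which
preserve the connection and project to Killing fields. We have just shown that it
maps onto the Lie algebra $\fg$ of $G$. Its elements are Killing fields of a
connection metric on the compact manifold $P$, so $\hat\fg$ is finite dimensional
and has an invariant inner product. The orthogonal complement of the kernel of
$\hat\fg\to\fg$ is then an ideal isomorphic to $\fg$. As $G$ is simply connected,
this ideal integrates to an action of $G$ on $P$ which commutes with $H$ and
covers the action on $\Soul$. The action of $K$ on the fiber over $eK$ gives the
required homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem B]
Assume (1). The horizontal distribution is a principal connection. If $X,Y$ span
a flat plane in $\Soul$, then O'Neill's formula for their horizontal lifts reads
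\[
0=k_P(\bar X,\bar Y)+\tfrac34\big|[\bar X,\bar Y]^{\mathrm{vert}}\big|^2 .
\]
Both terms are nonnegative, so $F(X,Y)=0$. This proves (2).

That (2) implies (3) is the combination of Corollary~\ref{C:parallel} and
Lemma~\ref{L:lift}.

Assume (3). Take bi-invariant metrics on $G$ and $H$, the first of which induces
the metric of $\Soul$. The quotient metric on $G\times_KH$ satisfies (1).
\end{proof}

The statement on sphere bundles in the introduction is proved in the same way. In
one direction, O'Neill's formula shows that the curvature of the connection
vanishes on flats, and we apply Theorem B to the frame bundle. In the other
direction, we use the quotient metric on $G\times_KS^{k-1}$.

\begin{proof}[Proof of Theorem A]
If $E$ is the normal bundle of the soul $\Soul$, then its normal connection is
flat on flats by Proposition~\ref{P:Wal}. By Theorem B, the orthonormal frame
bundle of $E$ is isomorphic to $G\times_KO(k)$, so $E$ is homogeneous. The
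converse is Lemma~\ref{L:easy}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Lie}]
The irreducible factors of $L$ are its simple factors, and all of them have rank
at least two. Here $G=L\times L$ and $K$ is the diagonal. The subgroup
$L\times\{e\}$ acts simply transitively on the base, so it trivializes every
homogeneous bundle.
\end{proof}

\section{Proof of Theorems C and D}

\begin{proof}[Proof of Theorem C]
Fix a base point $(o,q)\in\Soul\times N$ and identify the fiber of $E$ there with
$\R^k$. Let $H_0,H_1\subset O(k)$ be the closures of the holonomy groups of the
normal connection over $\Soul\times\{q\}$ and over $\{o\}\times N$. Let
$P_0\to\Soul$ and $P_1\to N$ be the corresponding reductions of the frame
bundles. Thus $P_0$ consists of the frames $\tau_{\gamma}h_0$, where $h_0\in H_0$
and $\tau_{\gamma}$ is parallel transport along a path $\gamma$ in $\Soul$
starting at $o$, and similarly for $P_1$.

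A plane spanned by a vector tangent to $\Soul$ and a vector tangent to $N$ is
flat, so $\RN$ vanishes on it by Proposition~\ref{P:Wal}. Hence, for paths
$\gamma$ in $\Soul$ and $\sigma$ in $N$ starting at $o$ and $q$, the connection is
flat over the square $(s,t)\mapsto(\gamma(s),\sigma(t))$. Let
$\tau_{\gamma,\sigma}$ be parallel transport across this square from $(0,0)$ to
$(1,1)$. Taking $\gamma$ and $\sigma$ to be loops shows that $H_0$ and $H_1$
commute. Preceding $\gamma$ or $\sigma$ by a loop multiplies
$\tau_{\gamma,\sigma}$ on the right by the holonomy of that loop. So the map
\[
(\tau_{\gamma}h_0,\ \tau_{\sigma}h_1,\ v)\longmapsto\tau_{\gamma,\sigma}h_0h_1v
\]
is well defined, and it induces an isomorphism
\[
(P_0\times P_1)\times_{H_0\times H_1}\R^k\cong E .
\]

The connection on $P_0$ is flat on flats, so $P_0\cong G\times_KH_0$ by Theorem
B. Since $H_0$ commutes with $H_1$, the homomorphism $K\to H_0$ defines an action
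of $K$ on the fibers of $E_N=P_1\times_{H_1}\R^k$, and $E\cong G\times_KE_N$. If
$\Soul=L$ is a Lie group, the action of $L\times\{e\}$ identifies this bundle with
$L\times E_N$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Suppose not. Then there are metrics $g_i\to g_0$ in $C^2$ such that each
$(\Soul,g_i)$ is a soul with normal bundle $E$, and all $2$-planes normal to it
have curvature at most $\Lambda$. Any two Euclidean structures on $E$ are
isomorphic, so we may regard the normal connections as connections $A_i$ on one
frame bundle $P$. By Proposition~\ref{P:Wal}, their curvatures satisfy
\[
|F_i(X,Y)|^2\le C\Lambda\,k_{g_i}(X,Y),
\]
where $C$ depends only on the rank of $E$. So the $F_i$ are uniformly bounded, and
they tend uniformly to zero on the flat planes of $g_0$. By Lemma~\ref{L:span},
$\sup|F_i^{\perp}|\to0$, where the splitting is that of $g_0$.

Run the Yang--Mills flow of the metric $g_0$ from each $A_i$. By (Y1) the
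solutions exist, with uniformly bounded curvature, up to a time $t_0$ independent
of $i$. By Lemma~\ref{L:preserve}, $\sup|F_i^{\perp}(t_0)|\to0$. By (Y2) and (Y3),
a subsequence of the connections $A_i(t_0)$ converges smoothly, after gauge
transformations, to a connection on $P$. The limit is flat on flats. So $E$ is
homogeneous by Theorem B, contrary to our assumption.
\end{proof}

\end{document}
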